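\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ball}{\mathbb B}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}{\mathfrak s}
\newcommand{\mq}{\mathfrak q}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\title{The Fractional Cross-Diffusion System as the Mean-Field Limit\\ of Riesz Particles without Cut-off}
\author{Claude}
\date{Autonomous unpublished manuscript}

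\begin{document}
\maketitle

\begin{abstract}
We derive the fractional cross-diffusion system of Daus, Ptashnyk and Raithel from several species of point particles that are driven by $2\alpha$-stable noise and repel each other with the bare Riesz force of size $|x|^{-d-\beta}$. This force is not locally integrable, and we do not regularize it. The interaction matrix may be any matrix with positive entries, so the dynamics need not have an energy. For all $2\alpha>1+\beta$, the trajectories converge at an algebraic rate to independent McKean--Vlasov processes, as long as the macroscopic solution stays bounded. Brownian noise is included when $d\ge2$. The main tool is a large-time estimate, at every order, for the cumulants of finite subsystems, which we prove by renormalization in time.
\end{abstract}

\section{Introduction}

Populations that disperse by long jumps and avoid crowded regions can be modelled by the system
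\begin{equation}\label{pde}
\partial_tu_i+\sigma_i(-\Delta)^\alpha u_i-\diver\Big(\sum_{j=1}^na_{ij}u_i\nabla^\beta u_j\Big)=0\quad\text{in }(0,T)\times\R^d,\qquad u_i(0)=u_i^0,
\end{equation}
where $i=1,\dots,n$, $\beta\in(0,1)$ and $\nabla^\beta=\nabla(-\Delta)^{(\beta-1)/2}$. The transport term is a multi-species version of that of Caffarelli and V\'azquez \cite{CV}. Daus, Ptashnyk and Raithel \cite{DPR} introduced \eqref{pde}. For $2\alpha>1+\beta$ they solved it locally in time, and globally for small data, and obtained it as a many-particle limit. Global weak solutions under detailed balance were constructed in \cite{JZ}.

The pair force behind \eqref{pde} is explicit: $-\nabla^\beta f=K*f$ as a principal value, where
\[
K(x)=c_{d,\beta}\,\frac{x}{|x|^{d+1+\beta}},\qquad c_{d,\beta}>0 .
\]
This is the force of the Riesz potential $|x|^{-s}$ with $s=d-1+\beta\in(d-1,d)$. The particles of \cite{DPR} do not feel $K$ itself. Following Oelschl\"ager \cite{O} and Stevens \cite{St}, the force is mollified on a scale much larger than the distance between neighbours. A mollifier is also used in the later derivations with stable noise \cite{CHJZ,HJMRZ} and with several species \cite{CGH}. In this article we remove it.

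Most limit theorems for very singular forces without cut-off concern one species and rely on an energy. The modulated energy reaches all $s<d$ without noise \cite{Se}, and $s<d-2$ with Brownian noise \cite{RS}. The modulated free energy \cite{BJW,CRS} reaches all $s<d$ for Brownian gradient flows, by using their Gibbs structure. The recent method of Nguyen and Serfaty \cite{NS} for noiseless systems needs no energy, but for $s>d-2$ it applies on time intervals that shrink as the particle number grows. With stable noise, Salem \cite{Sa} treats planar forces no more singular than $|x|^{1-2\alpha}$. Two species with the bounded Newtonian force on the line are treated in \cite{DES}. We know of no earlier result without cut-off for several species and a force that is not locally integrable.

There is a specific obstacle. For one species, the weak formulation contains only the locally integrable combination $(\nabla\psi(x)-\nabla\psi(y))\cdot K(x-y)$. Between different species this cancellation is absent. A particle feels a force of order $N^{\beta/d}$ from its nearest neighbour alone, and one has to show that these forces average out up to $o(1)$. We must do this for a non-reversible dynamics with no known invariant measure.

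Section~\ref{s:results} states the results. The two convergence theorems are proved in Sections~\ref{s:T1} and~\ref{s:T2}. They use two theorems on finite subsystems, which are proved independently of them in Sections~\ref{s:T3} and~\ref{s:T4}. Standard analytic facts are collected in the Appendix.

\subsection{The microscopic dynamics}

Species $i$ has $N_i=\lfloor N\|u_i^0\|_1\rfloor$ particles. We write $i(k)$ for the species of particle $k$, and $a_{kl}$ for $a_{i(k)i(l)}$. The positions solve
\begin{equation}\label{sde}
dX_k=\frac1N\sum_{l\ne k}a_{kl}K(X_k-X_l)\,dt+dL_k ,
\end{equation}
where $L_k$ is a L\'evy process with generator $-\sigma_{i(k)}(-\Delta)^\alpha$, and $X_k(0)$ has density $u^0_{i(k)}/\|u^0_{i(k)}\|_1$. All noises and initial positions are independent. The empirical measures are $S_i^N(t)=N^{-1}\sum_{i(k)=i}\delta_{X_k(t)}$. Throughout we assume
\begin{equation}\label{ass}
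\alpha\in(\tfrac12,1],\qquad\beta\in(0,1),\qquad1+\beta<2\alpha<d+1,\qquad\sigma_i>0,\qquad a_{ij}>0,
\end{equation}
and we set
\[
q=d+\beta,\qquad\gamma=2\alpha-1-\beta\in(0,1).
\]
The inequality $2\alpha<d+1$ excludes only Brownian motion on the line.

Multiplying lengths by $\Lambda$ and times by $\Lambda^{2\alpha}$ preserves the noise and multiplies the coupling constant by $\Lambda^{d-\gamma}$. For fixed $g>0$ put
\begin{equation}\label{micro}
\Lambda=(gN)^{1/(d-\gamma)},\qquad\lambda=N\Lambda^{-d}=g^{-1}\Lambda^{-\gamma}.
\end{equation}
In these \emph{microscopic units}, \eqref{sde} is a gas with coupling $g$ and density of order $\lambda\to0$.

\subsection{Finite subsystems and their cumulants}

For a set $B$ of $m$ particles, consider the isolated system
\begin{equation}\label{few}
dX=b(X)\,dt+dL,\qquad b_k(x)=g\sum_{l\in B\setminus\{k\}}a_{kl}K(x_k-x_l),\quad k\in B .
\end{equation}
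Let $P_t^B(x,dy)$ be its transition kernel, and let $P^0_t$ be the kernel without drift. For a partition $\pi$ of $B$ write $P_t^\pi=\bigotimes_{E\in\pi}P_t^E$, and likewise $Q^\pi_t$. The cumulants $Q_t^B$ are defined by either of the equivalent relations
\[
P_t^B=\sum_\pi Q_t^\pi,\qquad Q_t^B=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\,P_t^\pi .
\]
They are invariant under common translations and under $x\mapsto-x$, and $Q_t^B1=0$ for $m\ge2$. Let $\pi\vee\pi'$ be the finest partition that is coarser than both $\pi$ and $\pi'$. Grouping the terms of $P_t^BP_s^B$ according to $\pi\vee\pi'$ gives
\begin{equation}\label{semi}
Q^B_{t+s}=\sum_{\pi\vee\pi'=\{B\}}Q_t^\pi Q_s^{\pi'} .
\end{equation}

We show that the integral of $Q^B_t$ over relative positions grows essentially like $t^{(m-1)\gamma/2\alpha}$, as the macroscopic scaling predicts. A microscopic drift would make it grow faster. When \eqref{semi} is iterated, reflection symmetry removes such a drift at every scale and every order. The expansion of an observable in cumulants is then accurate up to almost macroscopic times, and a stopping time lets us join these time intervals.

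Several ideas have antecedents. Expansions of observables in cumulants of evolution operators appear in \cite{BG}, and a different use of dual cumulants for singular forces is made in \cite{BDJ}. Blocking in time, with a symmetry that removes the drift, follows the approach of Bricmont and Kupiainen \cite{BK} to random walks in random environments. We also use the stopping-time method of \cite{St,DPR}, the dyadic decomposition behind stochastic sewing \cite{Le}, and the synchronous coupling of \cite{Sz}. Our Lyapunov function is a weighted sum over clusters, in the spirit of \cite{Gr}.

\subsection{Further notation}

For configurations, $|x|=\max_k|x_k|$, $x_E=(x_k)_{k\in E}$, and $\ball_r(x)$ is a ball. We set $\jp x=1+|x|$ and
\[
\delta(x)=\min_{k\ne l}|x_k-x_l|,\qquad\omega(t,x)=\min\{t,1,\delta(x)^{1+q}\}^{-1/2\alpha}.
\]
Kernels are evaluated only where $\delta>0$. The free transition density of any species is denoted by $p_t$, and
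\[
\bar p_t(x)=t^{-d/2\alpha}\jp{x/t^{1/2\alpha}}^{-d-2\alpha}.
\]
On configurations, both symbols denote products over the particles. On $n$-tuples of functions or measures, $P^0_t$ acts componentwise. The space $C^\theta$ consists of bounded H\"older functions, and
\[
d_{BL}(\mu_1,\mu_2)=\sup\Big\{\int\psi\,d(\mu_1-\mu_2):\|\psi\|_\infty+\|\nabla\psi\|_\infty\le1\Big\}.
\]
The constants $c,C>0$ and those in $\lesssim$ may change from line to line and never depend on $N$.

\section{Formulation of the main results}\label{s:results}

Let $\mathcal B(f)_i=f_i\sum_ja_{ij}K*f_j$. Let the data $u_i^0\in L^1\cap C^\theta$ be non-negative and non-zero, with $\theta>\beta$. After decreasing $\theta$ we may assume
\begin{equation}\label{theta}
\beta<\theta<\min\{2\alpha-1,\tfrac32\beta\},\qquad\text{so that}\qquad\mu:=\frac{1+\theta}{2\alpha}<1 .
\end{equation}

\begin{definition}
A \emph{regular solution} of \eqref{pde} on $[0,T]$ is a function $u$, bounded on $[0,T]$ with values in $(L^1\cap C^\theta)^n$, such that $u(t)=P^0_tu^0-\int_0^tP^0_{t-s}\diver\mathcal B(u(s))\,ds$.
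\end{definition}

A unique regular solution exists for as long as $\|u(t)\|_\infty$ stays bounded; see the Appendix. For integrable data, the local solutions and the global small solutions of \cite{DPR} in $H^s$, $s>d/2+2$, are regular. Given $u$, we define independent processes by
\[
d\bar X_k=v_{i(k)}(t,\bar X_k)\,dt+dL_k,\qquad\bar X_k(0)=X_k(0),\qquad v_i=\sum_ja_{ij}K*u_j .
\]
The law of $\bar X_k(t)$ has density $u_{i(k)}(t)/\|u^0_{i(k)}\|_1$. Our main result is propagation of chaos for the trajectories.

\begin{theorem}\label{T1}
Assume \eqref{ass}, and let $u$ be a regular solution on $[0,T]$. There are $c=c(d,\alpha,\beta,\theta)>0$ and $C$ such that the solution of \eqref{sde} satisfies
\[
\max_k\ \E\Big[1\wedge\sup_{0\le t\le T}|X_k(t)-\bar X_k(t)|\Big]\le CN^{-c}.
\]
\end{theorem}

\begin{remark}[Coefficients]
We assume neither symmetry, detailed balance, definiteness nor smallness of $(a_{ij})$. Unlike \cite{DPR}, we require positive entries. We use this to prevent collisions, which are not an issue for a mollified force.
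\end{remark}

\begin{remark}[Exponents]
The theorem covers all $d,\alpha,\beta$ of \cite{DPR}. It is false for $d=\alpha=1$: the particles then keep their order (Section~\ref{s:T3}, Step 2), whereas the $\bar X_k$ cross. If $2\alpha<1+\beta$, the linearization of \eqref{pde} at a positive constant state is ill-posed for some positive matrices, for instance when $n=2$ and $\det(a_{ij})<0$. We make no claim for $2\alpha\le1+\beta$. The exponent $c$ is small, and we have not tried to optimize it.
\end{remark}

The second theorem is the conclusion of \cite[Theorem 2]{DPR}, now for the bare force.

\begin{theorem}\label{T2}
Under the same assumptions,
\[
\E\sum_{i=1}^n\sup_{0\le t\le T}d_{BL}\big(S_i^N(t),u_i(t)\big)\longrightarrow0 .
\]
If the $u_i^0$ have finite first moments, the left-hand side is $O(N^{-c})$.
\end{theorem}

The remaining two theorems concern \eqref{few}. The first shows in particular that \eqref{sde} is well-posed.

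\begin{theorem}\label{T3}
Assume \eqref{ass}, $g\in(0,1]$ and $\delta(x)>0$. Then \eqref{few} has a unique global solution starting at $x$, and no two particles meet. There is $\nu_0=\nu_0(d,\alpha,\beta)>0$ such that, for $t\le t_*$ and $r>0$,
\begin{equation}\label{kato}
g\,\E\int_0^t\omega(t-s,X(s))\,ds\le C,\qquad\PP\Big[\int_0^t|b(X(s))|\,ds>rg^{\nu_0}\Big]\le Ce^{-cr}.
\end{equation}
Here $c,C$ depend on $m$ and $t_*$, but not on $x$ or $g$. Moreover, for all $t,\eps>0$,
\begin{equation}\label{nocoll}
\PP\Big[\inf_{s\le t}\delta(X(s))\le\eps\Big]\le C_{m,g}\,\eps^{1/2}\big(t+\delta(x)^{-1/2}\big).
\end{equation}
All of this remains true if an adapted drift bounded by $1$ is added, if the jumps larger than $1$ are removed, or both.
\end{theorem}

To state the cumulant estimate we need some norms. For a kernel $Q$, a function $F\ge0$ and $\emptyset\ne I\subset B$, let
\[
|Q|_r(x)=\int\Big\langle\frac{y-x}r\Big\rangle|Q|(x,dy),\qquad F^*(x)=\sup_{|x'-x|\le1}F(x'),\qquad\|F\|_I=\sup_{x_I}\int F^*(x)\,dx_{B\setminus I}.
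\]
Label one particle of $B$ by $1$. For translation-invariant $Q$ let
\[
\tn Q_{r,\vartheta}=\int_{\{x_1=0\}}\int w_{r,\vartheta}(x,y)\,|Q|(x,dy)\,dx,\qquad
w_{r,\vartheta}=\Big\langle\frac{y-x}r\Big\rangle^{1+\theta-\vartheta}\Big\langle\frac{|y-x|+\diam x}r\Big\rangle^{\vartheta}.
\]
Finally, put $\chi^B_t(x)=\int(y-x)\,Q_t^B(x,dy)$. For two particles define the first-order term
\[
\Theta_t=\int_0^tP_s^0\,b^{>}\!\cdot\nabla P^0_{t-s}\,ds,\qquad b^>=b\,\one_{|x_1-x_2|>1}.
\]

\begin{theorem}\label{T4}
Assume \eqref{ass} and \eqref{theta}. Let $0<\nu<\min\{\beta/4,(1-\gamma)/2,d+1-2\alpha\}$, $\gamma_+=\gamma+2\nu$ and $M\in\N$. There is $g\in(0,1]$ such that the following bounds hold for $m=|B|\le M$, uniformly in $t$, with $r=(1+t)^{1/2\alpha}$.
\begin{itemize}
\item[i)] For $t\ge0$ and $\emptyset\ne I\subset B$ we have $\|F_t^B\|_I\lesssim r^{\gamma_+|B\setminus I|}$, where
\[
F_t^B=\sup_{t<s\le t+1}\Big(|Q_s^B|_r+\omega(s,\cdot)^{-1}|\nabla_xQ_s^B|_r+r^{\nu/2-1}|\chi_s^B|\Big).
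\]
\item[ii)] For $t\ge1$ we have $\tn{Q_t^B}_{r,\beta-\nu}\lesssim r^{\gamma_+(m-1)}$. If $m=2$, then also $\tn{Q_t^B-\Theta_t}_{r,\theta}\lesssim r^{\gamma_+}$.
\item[iii)] For $1\le h\le t/2$ we have $\big\||Q_t^B-P_h^0Q^B_{t-h}|_r\big\|_{\{1\}}\lesssim(h/t)^{\gamma/2\alpha}r^{\gamma_+(m-1)}$.
\end{itemize}
\end{theorem}

By \eqref{micro}, the choice of $g$ only fixes the microscopic unit of length. It is not a smallness assumption on \eqref{sde}.

\section{Argument for Theorem \ref{T1}}\label{s:T1}

We stop the process when it becomes too dense or its drift becomes too large. Before this time we bound its correlations, which allows us to use Theorem~\ref{T4}. The resulting expansion shows that stopping is unlikely, and it identifies the drift. Throughout, $N$ is large.

\step{Step 1: Scales and a stopping time.}
Choose $R$ with $R^{d+7}\asymp N^{-\gamma/5d}$ and $T/R^{2\alpha}\in\N$. Put
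\[
\tau=R^{2\alpha},\qquad t_j=j\tau,\qquad h=N^{-\alpha/d}.
\]
In Steps 1--5 we use the microscopic units \eqref{micro} and keep the letters $T,\tau,t_j,h$ for the rescaled times. Thus $\tau=(\Lambda R)^{2\alpha}$ there. We also introduce the microscopic quantities
\[
r_0=N^\iota,\qquad\tau_0=r_0^{2\alpha},\qquad\varrho=\lambda^{-1/d}r_0^{-2}.
\]
Fix $\nu$, admissible in Theorem~\ref{T4}, and $\iota>0$ so small that
\begin{equation}\label{par}
\Lambda^{5\nu}r_0^{3d}\lesssim R^{-(\theta-\beta)/2},\qquad\varrho\ge r_0^3,\qquad\nu<\nu_0(d-\gamma).
\end{equation}
Since $\theta-\beta<\gamma$, it follows that
\begin{equation}\label{small}
\lambda(\Lambda R)^{\gamma_+}r_0^{2d}\lesssim R^\gamma\Lambda^{2\nu}r_0^{2d}\lesssim R^{\gamma/2}.
\end{equation}
The other parameters are chosen in this order: $M_0$ and $A$ (Step 3), $p$ (Step 5), $M$ (Step 4), and finally $g$ from Theorem~\ref{T4}. Constants may depend on all of them, but no exponent depends on $g$.

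Let $D_k=X_k-X_k(0)-L_k$ be the accumulated drift, extended by zero to negative times. Let $t^N$ be the minimum of $T$ and the first time $t$ at which one of the following happens:
\begin{itemize}
\item[(a)] $t\in\tau\N_0$ and $\lambda^{-1}\sum_{i(k)=i}p_\tau(x-X_k(t))>\|u\|_\infty+3$ for some $i$ and $x$;
\item[(b)] $|D_k(t)-D_k(s)|\ge r_0^{-\nu/4}\max\{t-s,\tau_0\}^{1/2\alpha}$ for some $k$ and $s\in[t-3\tau,t]$;
\item[(c)] $\int_{t-\tau_0}^t|\dot D_k|\ge r_0^{1-\nu}$ for some $k$, or $\delta(X(t))\le N^{-A}$.
\end{itemize}
Since $D_k$ is continuous, the drift thresholds in (b) and (c) are not exceeded up to and including $t^N$.

\step{Step 2: Correlations of the stopped process.}
Let $F\ge0$ be a translation-invariant function of $m$ positions. We claim that, for $s\ge0$,
\begin{equation}\label{corr}
\E\sum_{k_1,\dots,k_m\text{ distinct}}\ \sup_{s\le t\le(s+2\tau_0)\wedge t^N}F\big(X_{k_1}(t),\dots,X_{k_m}(t)\big)\lesssim Nr_0^d(\lambda r_0^d)^{m-1}\|F\|_{\{1\}},
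\end{equation}
where an empty supremum is zero. For fixed indices, $x\in(\R^d)^m$ and $s'\le s$, put
\[
\Pi(s',x)=\one_{s'\le t^N}\prod_{l=1}^m\bar p_{s+\tau_0-s'}\big(x_l-X_{k_l}(s')\big).
\]
We have $F(y)\lesssim\int F^*(x)\one_{|x-y|\le1}\,dx$. By (b), the drift moves a particle by at most $r_0$ during the window. By the strong Markov property, $L_k$ visits $\ball_{2r_0}(z)$ before time $2\tau_0$ with probability
\[
\lesssim\PP\big[L_k(2\tau_0)\in\ball_{3r_0}(z)\big]\lesssim r_0^d\,\bar p_{\tau_0}(z).
\]
The noises are independent, so a summand in \eqref{corr} has expectation $\lesssim r_0^{dm}\int F^*(x)\,\E\Pi(s,x)\,dx$.

Suppose that $(s-2\tau)_+\le s''<s'\le s$ and $s+\tau_0-s''\le r_0^{\alpha\nu/2}(s+\tau_0-s')$. On $\{s'\le t^N\}$, condition (b) bounds the drift over $[s'',s']$ by $(s+\tau_0-s')^{1/2\alpha}$. Dropping this drift changes $\Pi(s',x)$ by a bounded factor. Integrating over the noise and using \eqref{heat}, we get
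\[
\E[\Pi(s',x)\mid\mathcal F_{s''}]\lesssim\Pi(s'',x)\one_{s''<t^N}.
\]
A bounded number of such steps leads to the last grid time $s_0\le s-\tau$, or to $s_0=0$ if $s<\tau$.

In the first case (a) has not happened at $s_0$. Hence every ball of radius $\tau^{1/2\alpha}$ contains $\lesssim\lambda\tau^{d/2\alpha}$ particles, and $\sum_k\bar p_{s+\tau_0-s_0}(\cdot-X_k(s_0))\lesssim\lambda$. In the second case the same bound holds in expectation, and the positions are independent. We apply this bound to $m-1$ of the factors. The remaining factor, summed over $k_1$, has integral $\lesssim N$. This proves \eqref{corr}.

\step{Step 3: Clusters, and exclusion of (c).}
For an integer $s\le t^N$, join $k$ and $l$ if their free paths $X(s)+L(t)-L(s)$ are within distance $3\varrho$ at some $t\in[s,s+2\tau_0]$. Let $F(x)$ be the probability that $M_0$ particles started at $x$ form a connected graph.

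Choose a spanning tree and integrate over its edge vectors. Each edge contributes the volume of a $(3\varrho+2)$-neighbourhood of the range of $L_k-L_l$ over the window. The number of balls of radius $r_0$ needed to cover this range has bounded moments of all orders. Therefore $\|F\|_{\{1\}}\lesssim\varrho^{d(M_0-1)}$. By \eqref{corr}, a component with at least $M_0$ particles occurs with probability $\lesssim Nr_0^{d-d(M_0-1)}$.

For large $M_0$ we thus obtain an event $\Omega'$, with $\PP[\Omega']\ge1-C/N$, on which all components are smaller than $M_0$ for all these $s$. By (b), different components stay $\varrho$ apart during the window, up to time $t^N$. On $\Omega'$ we conclude that
\begin{equation}\label{balls}
\text{every ball of radius $\varrho$ contains $O(1)$ particles at all times }t\le t^N .
\end{equation}
Since $q>d$, the external force on a component is $\lesssim\varrho^{-q}$. By \eqref{par} it is less than $1/\tau_0$.

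Now fix $s$ and a deterministic set $E$ with $|E|<M_0$. Until the external force on $E$ exceeds $1/\tau_0$, the process $X_E$ solves \eqref{few} with an added drift. After that time we continue it without the added drift. Dividing lengths by $r_0$ turns the coupling into $gr_0^{\gamma-d}$ and leaves the added drift below $1$. By \eqref{kato},
\[
\PP\Big[\int_s^{s+2\tau_0}|b(X_E)|>\tfrac12r_0^{1-\nu}\Big]\lesssim\exp\big(-cr_0^{\nu_0(d-\gamma)-\nu}\big).
\]
Next apply \eqref{nocoll} from a starting time in $[s,s+1]$ and average over that time. Since $\delta^{-1/2}\le\omega$, \eqref{kato} gives
\[
\PP\Big[\inf_{[s+1,s+2\tau_0]}\delta(X_E)\le N^{-A}\Big]\lesssim\tau_0N^{-A/2}.
\]
The same bound holds on $[0,1]$, because $\E\,\delta(X_E(0))^{-1/2}\lesssim1$. We take a union bound over $E$ and $s$, and choose $A$ large. Then (c) happens at $t^N$ with probability $O(1/N)$.

\step{Step 4: Expansion of observables.}
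For $m\le M$ define
\[
Z_m=\max_k\ \max_{j\in\N_0,\,j\le3\tau}\ \sup_{t\le t^N}\sum_{B\ni k,\,|B|=m}F_j^B(X_B(t)),\qquad Z=\sum_{m\le M}Z_m,\qquad Z'=\sum_{M/2\le m\le M}Z_m .
\]
A power $p'\in\N$ of the inner sum is a sum of products $F_j^{B_1}\cdots F_j^{B_{p'}}$, where all $B_l$ contain $k$. Let $B$ be their union. We integrate first over the variables that belong only to $B_{p'}$, and continue backwards. Theorem~\ref{T4}\,i) shows that the product has $\|\cdot\|_{\{k\}}$-norm $\lesssim(\Lambda R)^{\gamma_+(|B|-1)}$. Since $|B|\ge m$, summing \eqref{corr} over $j$ and over the time windows and using \eqref{small} yields
\begin{equation}\label{Z}
\E Z_m^{p'}\lesssim N^{C_0}R^{\gamma(m-1)/2}\qquad\text{for every }p'\in\N ,
\end{equation}
where $C_0$ is independent of $p'$ and $M$. In particular, every $L^{p'}$-norm of $Z$ is $O(N^\eps)$ for every $\eps>0$.

We call a term \emph{negligible} if it is $\lesssim N^{C_1}ZZ'$ with $C_1$ independent of $M$. Only finitely many exponents $C_1$ occur below. Given $p\ge2$, we use \eqref{Z} to choose $M$ so large that all these terms are $O(1/N)$ in $L^p(\PP)$.

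Let $I$ consist of one or two particles, and let $\psi$ be a function of their positions that is bounded with all derivatives. For $B\supset I$ put
\[
\psi_B(t)=\sum_{I\subset E\subset B}(-1)^{|B\setminus E|}P_t^E\psi .
\]
Because $Q^E1=0$ for $|E|\ge2$, this equals $\sum Q_t^\pi\psi$ over those partitions of $B$ all of whose blocks meet $I$. Write $V_l=g\sum_{k\ne l}a_{kl}K(x_k-x_l)\cdot\nabla_k$. By It\^o's formula (Section~\ref{s:T4}, Step 1), the drift of $s\mapsto P^E_{t-s}\psi(X_E(s))$ is $\sum_{l\notin E}V_lP^E_{t-s}\psi$. The drift of $\psi_B(t-s,X_B(s))$ is therefore
\[
\sum_{l\notin B}V_l\psi_B-\sum_{l\in B\setminus I}V_l\psi_{B\setminus\{l\}}.
\]
These expressions telescope, and we find that
\begin{equation}\label{mart}
\sum_{B\supset I,\,|B|\le M}\psi_B(t-s,X_B(s))\qquad\text{has drift}\qquad\sum_{B\supset I,\,|B|=M}\ \sum_{l\notin B}V_l\psi_B .
\end{equation}
Before $t^N$ we have $\delta\ge N^{-A}$, and each term on the right contains a cumulant of at least $M/2$ particles. Hence the integral of this drift over $s\in[t-3\tau,t]$, $s<t^N$, is negligible when $\|\psi\|_\infty\le1$.

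\step{Step 5: Exclusion of (b).}
Let $\chi_k(t,x)$ be the $k$-th component of $\sum\chi_t^B(x_B)$, summed over $B\ni k$ with $2\le|B|\le M$. Let $\Delta_{s,t}=D_k(t\wedge t^N)-D_k(s\wedge t^N)$. We apply \eqref{mart} to $\psi=x_k$. This is justified by approximation with uniformly Lipschitz functions, since $|\cdot|_r$ contains a first moment. For $t-s\le3\tau$ we obtain
\begin{equation}\label{cond}
\E[\Delta_{s,t}\mid\mathcal F_s]=\one_{s<t^N}\,\E\Big[\chi_k(t-s,X(s))-\one_{t^N<t}\,\chi_k\big(t-t^N,X(t^N)\big)+\text{negligible}\ \Big|\ \mathcal F_s\Big].
\end{equation}
If also $t-s\ge\tau_0$, the definition of $Z$ gives
\[
\big\|\E[\Delta_{s,t}\mid\mathcal F_s]\big\|_{L^p}\lesssim N^\eps r_0^{-\nu/2}(t-s)^{1/2\alpha}.
\]
Let $s,t\in\tau_0\N_0$. Divide $[s,t]$ into intervals $J$ of length $2^j\tau_0$, the last possibly shorter, and put $Y_j=\sum_J\E[\Delta_J\mid\mathcal F_{\inf J}]$. Then $Y_j-Y_{j+1}$ is a sum of martingale differences. By Burkholder's inequality and $\alpha\le1$,
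\[
\|Y_j-Y_{j+1}\|_{L^p}\lesssim\Big(\frac{t-s}{2^j\tau_0}\Big)^{1/2}N^\eps r_0^{-\nu/2}(2^j\tau_0)^{1/2\alpha}\lesssim N^\eps r_0^{-\nu/2}(t-s)^{1/2\alpha}.
\]
The same bound holds for $\Delta_{s,t}-Y_0$, whose increments are at most $2r_0^{1-\nu}$ by (c). There are $O(\log N)$ levels, so
\[
\|\Delta_{s,t}\|_{L^p}\lesssim r_0^{-\nu/3}(t-s)^{1/2\alpha}.
\]
Choose $p$ large. By Markov's inequality, with probability $1-O(1/N)$ we have $|\Delta_{s,t}|\le\frac12r_0^{-\nu/4}(t-s)^{1/2\alpha}$ for all $k$ and all such $s,t$. Passing to arbitrary times costs at most $2r_0^{1-\nu}$. Thus (b) happens at $t^N$ with probability $O(1/N)$.

\step{Step 6: A law of large numbers for one time step.}
We return to the original units; $r_0$ remains the number $N^\iota$. Let $\rho^j=P^0_hS^N(t_j)$. By \eqref{balls}, $\|\rho^j\|_\infty\lesssim r_0^{2d}$ on $\Omega'\cap\{t_j\le t^N\}$.

For $m$ particles of species $i_1,\dots,i_m$, consider the measure
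\[
\mq(d\xi,d\zeta)=N^{m-1}Q^B_{\tau-h}(\xi,\xi+d\zeta)\,d\xi,\qquad\xi_1=0 .
\]
It is invariant under $(\xi,\zeta)\mapsto(-\xi,-\zeta)$. For $m=2$, let $\mq'$ be the corresponding measure for $Q-\Theta$. Evaluating the weights at $(\xi,\xi+\zeta)$, we can rewrite Theorem~\ref{T4}\,ii) as
\begin{equation}\label{qb}
\int w_{R,\beta-\nu}\,d|\mq|\lesssim(R^\gamma\Lambda^{2\nu})^{m-1},\qquad\int w_{R,\theta}\,d|\mq'|\lesssim R^\gamma\Lambda^{2\nu}.
\end{equation}
Define
\[
\mathcal N(f)_{i_1}=P_h^0\sum_{m=2}^M\frac1{(m-1)!}\sum_{i_2,\dots,i_m}\int\prod_{l=1}^mf_{i_l}(\cdot+\xi_l-\zeta_1)\,\mq(d\xi,d\zeta).
\]
We claim that
\begin{equation}\label{lln}
\rho^{j+1}=P^0_\tau\rho^j+\mathcal N(\rho^j)+\eta^j,\qquad\E\big[\|\eta^j\|_{L^1+L^2};\ \Omega',\ t_{j+1}\le t^N\big]\lesssim R^{d+7}.
\end{equation}

Fix a species $i$ and put $\phi_y=N^{-1}p_h(\cdot-y)$. Let $\Psi_s(y)$ be the left-hand expression in \eqref{mart} with $t=t_{j+1}$ and $\psi=\phi_y(x_k)$, summed over the particles $k$ of species $i$. Then $\Psi_{t_{j+1}}=\rho_i^{j+1}$. Define $\Psi^{(2)}_s(y)$ in the same way from $\phi_y(x_k)\phi_y(x_l)$, summed over ordered pairs $k\ne l$ of that species.

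The difference $\Psi_s^2-\Psi_s^{(2)}$ consists of three kinds of terms: products of two cumulants that share a particle, single cumulants that contain both $k$ and $l$, and disjoint products with more than $M$ particles in total. Uniformly in $z,z'$ we have
\begin{equation}\label{phi}
\int\phi_y(z)\phi_y(z')\,dy\lesssim N^{-3/2}.
\end{equation}
So for $s\le t^N$, the first two kinds have $L^1(dy)$-norm $\lesssim N^{-1/2}Z^2$, and the third is negligible. By \eqref{mart}, the stopped process
\[
\int\big(\Psi_s^{(2)}-2\Psi_{t_j}\Psi_s+\Psi_{t_j}^2\big)\,dy,\qquad t_j\le s\le t_{j+1},
\]
is a martingale up to a negligible term. Consequently
\[
\E\big[\|\Psi_{t_{j+1}\wedge t^N}-\Psi_{t_j}\|_2^2;\ t_j<t^N\big]\lesssim N^{-1/2}\,\E Z^2+N^{-1}\lesssim N^{-2/5}.
\]

We now make two replacements in $\Psi_{t_j}$. First we replace $Q_\tau^B$ by $P_h^0Q^B_{\tau-h}$. By \eqref{corr} and Theorem~\ref{T4}\,iii), the expected $L^1$-error on $\{t_j\le t^N\}$ is controlled by
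\begin{equation}\label{repl}
\E\,\one_{t_j\le t^N}\frac1N\sum_{|B|\le M}\big|Q^B_\tau-P_h^0Q^B_{\tau-h}\big|_R(X_B(t_j))\lesssim r_0^d\,(h/\tau)^{\gamma/2\alpha}\lesssim R^{d+7}.
\end{equation}
Second, we add the terms in which two particle indices coincide. The sums over particles then become integrals against $\rho^j$, and the result is $(P^0_\tau\rho^j+\mathcal N(\rho^j))_i$. To bound the added terms, use \eqref{phi} for one coinciding pair and $\|\rho^j\|_\infty$ for the other factors. By \eqref{qb} and \eqref{small}, their $L^1$-norm is $\lesssim N^{-1/2}$. This proves \eqref{lln}.

Independence gives $\E\|\rho^0-P^0_hu^0\|_2^2\lesssim N^{-1/2}$. By Markov's inequality there is $\Omega''\subset\Omega'$, with $\PP[\Omega'']\ge1-CR$, on which the initial error and all $\eta^j$ with $t_{j+1}\le t^N$ have norm at most $R^{d+4}$. By Steps 3 and 5 we may assume that neither (b) nor (c) happens at $t^N$ on $\Omega''$.

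\step{Step 7: Comparison with the macroscopic system, and exclusion of (a).}
We work on $\Omega''$. The errors $\eta^j$ need not be uniformly small, so we separate them off by setting
\[
f^0=P_h^0u^0,\qquad f^{j+1}=P_\tau^0\rho^j+\mathcal N(f^j),\qquad e^j=\rho^j-f^j .
\]
We use a H\"older norm that ignores scales below $R$:
\[
\|f\|_*=\|f\|_\infty+\sup_{x,y}\frac{|f(x)-f(y)|}{(R+|x-y|)^\theta},\qquad z_j=\|f^j-u(t_j)\|_* .
\]
We show by induction that $z_j\le CR^c\le1$ whenever $t_j\le t^N$. To start, $z_0\lesssim(h/\tau)^{\theta/2\alpha}$.

By \eqref{qb} and \eqref{small}, $\mathcal N$ is $\frac12$-Lipschitz in $L^1+L^2$ on functions bounded by $Cr_0^{2d}$. Since $e^{j+1}=\mathcal N(\rho^j)-\mathcal N(f^j)+\eta^j$, we have along the induction
\begin{equation}\label{ej}
\|e^j\|_{L^1+L^2}\le2R^{d+4},\qquad\|P^0_{\tau-h}e^j\|_*\lesssim R^3 .
\end{equation}
Let $\mathcal B_N$ be $\mathcal B$ with $K$ replaced by $K_N=K\one_{|x|>1/\Lambda}$. Writing out the contribution of $\Theta$, we get
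\begin{equation}\label{scheme}
f^{j+1}=P^0_\tau f^j-\int_0^{\tau-h}P^0_{\tau-s}\diver\mathcal B_N(P_s^0f^j)\,ds+\mathcal R^j+P_\tau^0e^j .
\end{equation}
Here $\mathcal R^j$ collects the terms with $m\ge3$, for which we put $\vartheta=\beta-\nu$, and the terms with $\mq'$, for which we put $\vartheta=\theta$.

For one such term let $G_\xi=\prod_lf^j_{i_l}(\cdot+\xi_l)$, and write $\partial_\zeta G=G(\cdot-\zeta_1)-G$. The measure is even and annihilates functions of $\xi$ alone. Therefore
\[
\int G_\xi(\cdot-\zeta_1)\,d\mq=\int\partial_\zeta\Big[G_\xi-G_0-\tfrac12\big(G_0(\cdot+\zeta_1)-G_0\big)\Big]\,d\mq ,
\]
and the same holds for $\mq'$. The bracket is $\lesssim(R+|\xi|+|\zeta|)^\vartheta$, because $\|f^j\|_*\lesssim1$. Moreover $\|P_t^0\partial_\zeta G\|_*\lesssim(R+|\zeta|)(t+\tau)^{-\mu}\|G\|_\infty$ for $t\le T$. Now \eqref{qb} and \eqref{par} give
\begin{equation}\label{Rj}
\|P_t^0\mathcal R^j\|_*\lesssim(t+\tau)^{-\mu}\big(R^{1+\beta-\nu+2\gamma}\Lambda^{4\nu}+R^{1+\theta+\gamma}\Lambda^{2\nu}\big)\lesssim\tau\,(t+\tau)^{-\mu}R^{(\theta-\beta)/2}.
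\end{equation}
For $s\le\tau$ we have $\|P_s^0f\|_{C^\theta}\lesssim(\tau/s)^{\theta/2\alpha}\|f\|_*$. Together with the mild equation for $u$, this yields
\begin{equation}\label{inside}
\|P_s^0f^j-u(t_j+s)\|_{C^\theta}\lesssim(\tau/s)^{\theta/2\alpha}z_j+\tau^{1-\mu}.
\end{equation}
We iterate \eqref{scheme}, subtract the mild equation, and use \eqref{ej}, \eqref{Rj}, \eqref{inside} and \eqref{Kb}. The quadratic term obeys a bound linear in \eqref{inside}, because $\|P_s^0f^j\|_\infty\lesssim1$. Replacing $K$ by $K_N$ costs $\Lambda^{\beta-\theta}$, and the omitted intervals of length $h$ cost $(h/\tau)^{1-\mu}$. We arrive at
\[
z_j\le CR^c+C\sum_{l<j}\tau\,(t_j-t_l)^{-\mu}z_l .
\]
Multiply by $e^{-at_j}$, where $a$ is so large that $C\int_0^\infty t^{-\mu}e^{-at}dt\le\frac12$. This gives $z_j\lesssim R^c$ and closes the induction.

By \eqref{ej}, $\|P^0_\tau S^N(t_j)\|_\infty=\|P^0_{\tau-h}\rho^j\|_\infty\le\|u\|_\infty+2$. So (a) does not happen, and $t^N=T$ on $\Omega''$.

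\step{Step 8: The trajectories.}
By (b), the increments of the stopped drift within one time step are at most $r_0^{-\nu/4}R$. By Doob's inequality, replacing each $\Delta_{t_j,t_{j+1}}$ by its conditional mean changes the partial sums uniformly by
\[
O\big(r_0^{-\nu/4}R\,\tau^{-1/2}\big)=O(N^{-c})\qquad\text{in }L^2(\PP).
\]
In \eqref{cond}, the events $\{t_j<t^N<t_{j+1}\}$ are disjoint. The corresponding terms thus contribute $O(R\,\E Z)$ in total. It remains to identify $\chi_k(\tau,X(t_j))$.

The two replacements of Step 6 turn it into $P_h^0\mathcal V(\rho^j)_{i(k)}(X_k(t_j))$, where
\[
\mathcal V(f)_{i_1}=\sum_{m=2}^M\frac1{(m-1)!}\sum_{i_2,\dots,i_m}\int\zeta_1\prod_{l=2}^mf_{i_l}(\cdot+\xi_l)\,d\mq .
\]
Both \eqref{repl} and \eqref{qb} include the first moment of the displacement. Hence the error, averaged over $k$, has expectation $O(R^{d+7})$ on $\Omega''$. By \eqref{ej}, replacing $\rho^j$ by $f^j$ causes an averaged error
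\[
\lesssim\sum_i\int\rho_i^j\,\big|\mathcal V(\rho^j)_i-\mathcal V(f^j)_i\big|\lesssim R^{d+4}.
\]
Evenness gives $\int\zeta_1\,d\mq=\int\zeta_1\,d\mq'=0$, so we may subtract from each product its value at $\xi=0$. As in \eqref{Rj}, the terms with $m\ge3$ or with $\mq'$ are then $O(\tau R^c)$. By \eqref{inside} and \eqref{Kb}, the contribution of $\Theta$ to $\mathcal V(f^j)_i$ is
\[
\int_0^{\tau-h}P_s^0\sum_{i'}a_{ii'}K_N*P_s^0f^j_{i'}\,ds=\int_0^\tau P_s^0v_i(t_j+s)\,ds+O(\tau R^c).
\]
Finally we replace $P^0_{s+h}v_i(t_j+s)(X_k(t_j))$ by $v_i(t_j+s,X_k(t_j+s))$. By \eqref{lip} and (b), this costs $O(R(t_j+s)^{-1/2\alpha})$ in expectation. Summing over the $T/\tau$ steps, we obtain
\[
\E\Big[\frac1N\sum_k\sup_{t\le T}\Big|D_k(t)-\int_0^tv_{i(k)}(s,X_k(s))\,ds\Big|;\ \Omega''\Big]\lesssim N^{-c}.
\]
By \eqref{lip} and Gr\"onwall's inequality, the same bound holds for $N^{-1}\sum_k\sup_t|X_k-\bar X_k|$. The complement of $\Omega''$ has probability $O(R)$, and particles of one species are exchangeable. This proves Theorem~\ref{T1}.\qed

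\section{Argument for Theorem \ref{T2}}\label{s:T2}

Let $\bar S_i^N$ be the empirical measures of the $\bar X_k$. Theorem~\ref{T1} gives $\E\sup_td_{BL}(S_i^N,\bar S_i^N)\lesssim N^{-c}$.

Take a time grid of mesh $\eps$. Since $v$ is bounded, the $d_{BL}$-oscillation of $\bar S_i^N$ over a grid interval is at most an average of independent bounded variables with mean $O(\eps^{1/2\alpha})$. The oscillation of $u_i$ is $O(\eps^{1/2\alpha})$ as well. At each grid time, cover $\ball_{1/\eps}(0)$ by $O(\eps^{-2d})$ cubes of side $\eps$. On each cube, the masses of $\bar S_i^N$ and $u_i$ differ by $O(N^{-1/2})$ in expectation. Hence, for $k$ of species $i$,
\[
\E\sup_{t\le T}d_{BL}\big(\bar S_i^N(t),u_i(t)\big)\lesssim\eps^{1/2\alpha}+\eps^{-2d-1}N^{-1/2}+\PP\Big[\sup_{t\le T}|\bar X_k(t)|>1/\eps\Big].
\]
Let $\eps=N^{-1/(4d+4)}$. The last term tends to zero, and it is $O(\eps)$ if $u_i^0$ has a first moment.\qed

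\section{Proof of Theorem \ref{T3}}\label{s:T3}

We have no energy at our disposal. Instead we use that repulsive forces inside a group of particles always increase its diameter.

\step{Step 1: A Lyapunov function.}
For $\kappa\in(-1,1)\setminus\{0\}$ and weights $c_2,\dots,c_m>0$ put
\[
W(x)=\frac1\kappa\sum_{E\subset B,\,|E|\ge2}c_{|E|}(\diam x_E)^\kappa .
\]
Then $W=\max_aW^a$, where $a$ selects a pair in each $E$, and $W^a$ uses the distance of that pair in place of the diameter. We claim that the weights can be chosen, independently of $g$, so that
\begin{equation}\label{lyap}
b\cdot\nabla W^a(x)\ge cg\,\delta(x)^{\kappa-1-q}\qquad\text{whenever }W^a(x)=W(x).
\end{equation}

Let $r=\diam x_E=|x_k-x_l|$. For every $k'\in E$,
\[
(x_k-x_l)\cdot(x_k-x_{k'})\ge0\ge(x_k-x_l)\cdot(x_l-x_{k'}).
\]
So the forces inside $E$ increase $r^\kappa/\kappa$ at a rate of at least $2cg\,r^{\kappa-1-q}$. The forces from outside decrease it at a rate of at most $Cg\,r^{\kappa-1}\operatorname{dist}(x_E,x_{B\setminus E})^{-q}$.

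If this distance exceeds a large multiple of $r$, the loss is at most half the gain. Otherwise, adding a suitable particle to $E$ gives a set of diameter $\lesssim r$. In that case we use Young's inequality,
\[
Cr^{\kappa-1}\delta^{-q}\le\eps\,\delta^{\kappa-1-q}+C_\eps r^{\kappa-1-q}.
\]
Put $\Sigma_j=\sum_{|E|=j}(\diam x_E)^{\kappa-1-q}$ and $\Sigma_{m+1}=0$. For any $\eps_j>0$, the sets of size $j$ then contribute at least
\[
gc_j\big(c\,\Sigma_j-\eps_j\Sigma_2-C(\eps_j)\Sigma_{j+1}\big).
\]
Choose successively $c_2=1$, $\eps_j=c/(2mc_j)$ and $c_{j+1}=c_jC(\eps_j)/c$. The sum over $j$ is at least $cg\Sigma_2/2$, which proves \eqref{lyap}.

We may use a lower bound for the generator applied to the maximizing $W^a$ as if it held for $W$. To see this, apply It\^o's formula to $\eps\log\sum_ae^{W^a/\eps}$, stopped on leaving a compact subset of $\{\delta>0\}$. By convexity, its drift is at least a weighted mean of the drifts of the $W^a$. As $\eps\to0$, the weights concentrate on the maximizers.

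We also recall that $-(-\Delta)^\alpha|x|^\kappa=C_\kappa|x|^{\kappa-2\alpha}$ for $x\ne0$, where
\[
C_\kappa=-4^\alpha\,\frac{\Gamma(\frac{d+\kappa}2)\,\Gamma(\frac{2\alpha-\kappa}2)}{\Gamma(-\frac\kappa2)\,\Gamma(\frac{d+\kappa-2\alpha}2)} .
\]
This constant is positive if $\max\{0,2\alpha-d\}<\kappa<1$.

\step{Step 2: No collisions.}
The equation has a unique solution as long as $\delta$ stays away from zero, and almost surely no jump lands on $\{\delta=0\}$. Take $\kappa=-1/2$, so that $-W\asymp\delta^{-1/2}$. With or without the large jumps, and including the added drift, the drift of $-W$ is at most
\[
-cg\,\delta^{-3/2-q}+C\delta^{-1/2-2\alpha}+C\delta^{-3/2}\le C_{m,g},
\]
because $1+q>2\ge2\alpha$. Optional stopping gives \eqref{nocoll} and global existence. This step does not use $2\alpha<d+1$.

\step{Step 3: Occupation estimates.}
Now fix $\kappa$ with
\[
\max\{0,2\alpha-d\}<\kappa<\min\big\{1,(1+q)(1-\tfrac1{2\alpha})\big\}.
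\]
This is possible since $2\alpha<d+1<1+q$. The noise contributes at least $c\delta^{\kappa-2\alpha}$ to the drift of $W$. Since $W$ is $\kappa$-H\"older continuous, removing the large jumps changes this by $O(1)$. The added drift costs $C\delta^{\kappa-1}\le c\delta^{\kappa-2\alpha}+C$.

Put $q'=1+q-\kappa$ and $H=g\,\E\int_0^t\delta^{-q'}ds$, at first with localization. Since $|b|\lesssim1+g\delta^{-q'}$, estimate \eqref{lyap} gives
\[
H\lesssim1+\E|X(t)-x|^\kappa\lesssim1+H^\kappa .
\]
Hence $H\lesssim1$, uniformly in $x$ and $g$. Since $(1+q)/2\alpha<q'$, the first part of \eqref{kato} follows.

H\"older's inequality gives $\E\int_0^t|b|\lesssim g^{\nu_0}$ with $\nu_0=1-q/q'$. The same bound holds conditionally from any stopping time. By Markov's inequality, each further amount $Cg^{\nu_0}$ of $\int|b|$ is therefore accumulated with conditional probability at most $1/2$. This is the exponential tail in \eqref{kato}.\qed

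\section{Proof of Theorem \ref{T4}}\label{s:T4}

Steps 1--4 give estimates for $t\le t_*$, with constants that depend on $t_*$ but not on $g\in(0,1]$. Steps 5--7 extend them to all times. A tilde means that the jumps larger than $1$ have been removed; for $\alpha=1$ it has no effect. The generator of the noise is denoted by $\mathcal L$.

\step{Step 1: A gradient bound.}
We allow slightly more general systems. The singular force may act only inside the blocks of a partition, in which case $\delta$ and $\omega$ refer only to pairs in the same block. A drift $f$ with $|f|\le1$ and bounded derivatives of all orders may be added. Theorem~\ref{T3} applies to each block.

Let $U$ be bounded. Suppose that in $(0,t]\times(\ball_1(x)\cap\{\delta>0\})$ the functions $U$ and $\nabla U$ are continuous and
\[
\partial_tU=\mathcal LU+(b+f)\cdot\nabla U+G,\qquad|G|\le F\omega,
\]
where $F$ is a constant. Then
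\begin{equation}\label{grad}
|\nabla U(t,x)|\lesssim\omega(t,x)\big(\sup|U|+F\big).
\end{equation}
Indeed, let $s_0=c\,\omega(t,x)^{-2\alpha}$ with $c$ small, and let $\varphi$ be the integral curve of $b$ from $x$. The $s_0^{1/2\alpha}$-neighbourhood of $\varphi([0,s_0])$ lies within $\min\{1,\delta(x)\}/4$ of $x$, and $s_0|\nabla b|\lesssim1$ there. So Lemma~\ref{interior} applies to
\[
(s,y)\mapsto U\big(t-s_0(1-s),\ \varphi(s_0(1-s))+s_0^{1/2\alpha}y\big).
\]
The same proof works for $\tilde{\mathcal L}$, since $\mathcal L-\tilde{\mathcal L}$ is bounded on $L^\infty$. In that case we may first cut $U$ off, so the supremum in \eqref{grad} can be restricted to $(0,t]\times\ball_3(x)$.

Now smooth $K$ inside $\ball_\eps(0)$. For smooth $\psi$, the corresponding functions $P_t\psi$ are smooth. By \eqref{nocoll} they converge locally uniformly in $\{\delta>0\}$ as $\eps\to0$. By the H\"older bound in Lemma~\ref{interior}, so do their gradients. Thus \eqref{grad} and It\^o's formula apply to $P_t\psi$, and $x\mapsto P_t(x,\cdot)$ is $C^1$ in total variation on $\{\delta>0\}$.

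For \eqref{few}, translation invariance then shows that the one-particle marginals have densities. So the kernels $P^\pi_t$ do not charge $\{\delta=0\}$, and the compositions in \eqref{semi} are well defined.

\step{Step 2: Spatial decay without large jumps.}
For a pair $e=\{k,l\}$ write $x_e=x_k-x_l$. We claim that, for every $\eta>0$ and $r\ge0$,
\begin{equation}\label{tree}
\big(|\tilde Q_t^B|+\omega^{-1}|\nabla\tilde Q_t^B|\big)\big(x,\{|y-x|\ge r\}\big)\lesssim e^{-cr}\sum_{\text{trees on }B}\ \prod_{\text{edges }e}\jp{x_e}^{-q+\eta}.
\end{equation}
By \eqref{kato}, the displacement up to time $t_*$ has exponential tails. With the local form of \eqref{grad}, this bounds the left-hand side by $Ce^{-cr}$. By interpolation it suffices to treat $r=0$, and we may assume that $D=\diam x$ is large.

Let $\pi_0$ be the partition into components of the graph with edges $|x_e|\le D^\eps$. Call a pair \emph{far} if it joins two components. On each far pair, replace $K$ by a smooth truncation that agrees with $K$ at distances of at least $|x_e|/2$. This pair then produces a drift $f_e$ with $|f_e|\lesssim g|x_e|^{-q}$.

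Started in $\ball_3(x)$, the original and the modified systems agree except with probability $Ce^{-cD^\eps}$. Near $x$ their backward equations coincide. By \eqref{grad}, the modification therefore changes the left-hand side of \eqref{tree} by $O(e^{-cD^\eps})$.

For a partition $\pi$ and a set $\mathsf H$ of far pairs, let $P^{\pi,\mathsf H}$ be the modified version of $\tilde P^\pi$ in which all far pairs outside $\mathsf H$ are switched off. Put $f_e=0$ if $e$ joins two blocks of $\pi$. For $\|\psi\|_\infty\le1$ and a set $\mathsf G$ of far pairs, define
\[
U_{\mathsf G}=\sum_{\mathsf H\subset\mathsf G}(-1)^{|\mathsf G\setminus\mathsf H|}P_t^{\pi,\mathsf H}\psi .
\]
If $\mathsf G\ne\emptyset$, this function vanishes at $t=0$. It solves the backward equation of the system $(\pi,\mathsf G)$ with source $\sum_{e\in\mathsf G}f_e\cdot\nabla U_{\mathsf G\setminus\{e\}}$. Duhamel's formula, the first bound in \eqref{kato}, and \eqref{grad} give, by induction on $|\mathsf G|$,
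\begin{equation}\label{UG}
\sup\big(|U_{\mathsf G}|+\omega^{-1}|\nabla U_{\mathsf G}|\big)\lesssim\prod_{e\in\mathsf G}|x_e|^{-q}.
\end{equation}

The modified $\tilde P^\pi_t\psi$ equals $\sum_{\mathsf G}U_{\mathsf G}$. If $\mathsf H$ does not connect the blocks of $\pi_0$, the system splits into independent parts and its cumulant vanishes. So only those $\mathsf G$ that connect these blocks contribute to $\tilde Q^B_t$. Adding the edges of length at most $D^\eps$ to such a $\mathsf G$ gives a connected graph on $B$, from which we select a spanning tree. The right-hand side of \eqref{UG} is then $\lesssim D^{\eps qm}\prod\jp{x_e}^{-q}$, with the product over the tree. Since $D\lesssim\prod\jp{x_e}$, choosing $\eps$ small proves \eqref{tree}.

For $m=2$, Duhamel's formula reads
\[
U_{\{e\}}(t)=\int_0^t\tilde P_s^0\,f_e\cdot\nabla\big(\tilde P^0_{t-s}\psi+U_{\{e\}}(t-s)\big)\,ds .
\]
The first part is $\tilde\Theta_t\psi$, up to an exponentially small error at $x$. The second is $O(|x_e|^{-2q})$ by \eqref{UG}. Interpolating as before,
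\begin{equation}\label{pair}
|\tilde Q_t-\tilde\Theta_t|\big(x,\{|y-x|\ge r\}\big)\lesssim e^{-cr}\jp{x_1-x_2}^{-2q+\eta}.
\end{equation}

\step{Step 3: A submultiplicative norm.}
For a kernel $Q$ define the majorant
\[
\hat Q(x,y)=\sup_{|x'-x|\le1}|Q|\big(x',\ball_1(y)\big),
\]
which we regard as the kernel $\hat Q(x,y)\,dy$. It respects tensor products. Averaging the intermediate point over a unit ball shows that $\widehat{QQ'}\lesssim\hat Q\hat Q'$.

For a partition $\ps$, let $V_\ps$ be the space of configurations that are constant on its blocks. A non-negative kernel $G$ has \emph{type $\pi$} if it is invariant under translations by $V_\pi$. For such a kernel put
\[
[G]_\ps=\sup_x\int_{V_\ps/V_{\ps\vee\pi}}(G1)(x+z)\,dz .
\]
The integral is taken by fixing one block of $\ps$ inside each block of $\ps\vee\pi$ and translating the others. If $G'$ has type $\pi'$, then $GG'$ has type $\pi\vee\pi'$, and
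\begin{equation}\label{comp}
[GG']_\ps\le[G]_\ps\,[G']_{\ps\vee\pi}.
\end{equation}
To prove this, integrate first over $V_{\ps\vee\pi}/V_{\ps\vee\pi\vee\pi'}$. These translations commute with $G$, so they fall on $G'1$ and give the second factor. The remaining integral gives the first.

For kernels of type $\pi$, we replace $\diam x$ in the weight $w$ by the largest diameter of a block of $\pi$. By the triangle inequality, the weight of a composition is at most a constant times the product of the weights. Hence
\[
\|G\|_{(r)}=\max_\ps\ r^{-\gamma_+(|\ps|-|\ps\vee\pi|)}\,[w_{r,\beta-\nu}G]_\ps\qquad\text{satisfies}\qquad\|GG'\|_{(r)}\lesssim\|G\|_{(r)}\|G'\|_{(r)},
\]
uniformly in $r\ge1$. A tensor product is the composition of its factors, each extended by the identity, so it obeys the same bound. The norm decreases in $r$. Free kernels have as their type the partition into singletons. Since $1+\theta<2\alpha$, they satisfy $\|\hat P_t^0\|_{(r)}\lesssim1$ for $t\lesssim r^{2\alpha}$.

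\step{Step 4: Bounded times.}
Let $J$ be the sum, over the particles, of convolution with the L\'evy measure restricted to $|z|>1$, and let $|J|$ be its mass. Expanding in the large jumps and grouping as in \eqref{semi} gives
\begin{equation}\label{jumps}
Q_t^B=e^{-|J|t}\sum_{j\ge0}\int_{s_0+\dots+s_j=t}\ \sum_{\pi_0\vee\dots\vee\pi_j=\{B\}}\tilde Q^{\pi_0}_{s_0}J\tilde Q^{\pi_1}_{s_1}\cdots J\tilde Q^{\pi_j}_{s_j}.
\end{equation}
The majorants given by \eqref{tree} have finite norm, because $q-\eta-(\beta-\nu)>d$ for $\eta<\nu$. So does $\hat J$. By Step 3, the $j$-th term has a majorant of norm at most $C^{j+1}/j!$. A gradient falls on the first factor, and $\omega(s_0,x)\le(t/s_0)^{1/2\alpha}\omega(t,x)$ is integrable in $s_0$. Thus there is a kernel $G^B$, independent of $g$ and of $t\le t_*$, such that
\begin{equation}\label{bounded}
\hat Q_t^B+\big(\omega^{-1}\nabla Q_t^B\big)^{\wedge}\le G^B,\qquad\|G^B\|_{(1)}<\infty .
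\end{equation}

Next we show that, for $m\ge2$,
\begin{equation}\label{start}
\sup_{1\le t\le t_*}\|\hat Q_t^B\|_{(1)}\longrightarrow0\qquad\text{as }g\to0 .
\end{equation}
Let $H(t,x)$ be the total variation of $(P_t^B-P_t^0)(x,\cdot)$. Duhamel's formula bounds it by $C\,\E\int_0^t(t-s)^{-1/2\alpha}|b(X(s))|\,ds$. By \eqref{kato}, $\int_0^{t_*}H(t,x)\,dt\lesssim g^{\nu_0}$. Now average the identity
\[
P_t^B-P_t^0=(P_s^B-P_s^0)P^B_{t-s}+P_s^0(P^B_{t-s}-P^0_{t-s})
\]
over $s\in[t/2,t]$, where $p_s\lesssim p_t$. This gives $\sup_xH(t,x)\lesssim g^{\nu_0}$ for $1\le t\le t_*$. The free cumulants vanish, so $\hat Q_t^B\lesssim g^{\nu_0}$ pointwise.

The bound \eqref{bounded} also holds with $\theta$ and $\beta-\nu$ both increased by a small $\eps>0$. Hence the region $|y-x|+\diam x>r$ contributes $O(r^{-\eps})$ to the norm, while its complement contributes $O(r^Cg^{\nu_0})$. This proves \eqref{start}.

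\step{Step 5: The linear part of the renormalization.}
Let $t\ge1$, $r=t^{1/2\alpha}$, and let $n_0=\ell^{2\alpha}\ge3$ be an integer. Let $Q$ be a kernel on $m\ge2$ particles that is invariant under translation and reflection and satisfies $Q1=0$. Put
\[
\mathcal AQ=\sum_{j=0}^{n_0-1}A_j,\qquad A_j=P^0_{jt}\,Q\,P^0_{(n_0-1-j)t}.
\]
We claim that, with $C$ independent of $t$ and $\ell$,
\begin{equation}\label{lin}
\|\widehat{\mathcal AQ}\|_{(\ell r)}\le C\ell^{-\nu}\|\hat Q\|_{(r)},\qquad\tn{\mathcal AQ}_{\ell r,\theta}\le C\ell^{2\alpha-1-\theta}\tn Q_{r,\theta}.
\end{equation}

\emph{The term $j=0$.} By $Q1=0$ and \eqref{heat},
\[
\hat A_0(x,y)\lesssim\int\hat Q(x,z)\min\Big\{1,\frac{r+|z-x|}{\ell r}\Big\}\big(\bar p_{n_0t}(y-z)+\bar p_{n_0t}(y-x)\big)\,dz .
\]
Integrating the last bracket against $w_{\ell r,\beta-\nu}(x,y)\,dy$ gives $O(w_{\ell r,\beta-\nu}(x,z))$. Multiplied by the minimum, this is $\lesssim\ell^{-1}w_{r,\beta-\nu}(x,z)$. Thus $\|\hat A_0\|_{(\ell r)}\lesssim\ell^{-1}\|\hat Q\|_{(r)}$. Without any cancellation we also have $\tn{A_0}_{\ell r,\theta}\lesssim\tn Q_{r,\theta}$.

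\emph{The terms $j\ge1$.} Put $r_1=j^{1/2\alpha}r$, $r_2=(n_0-j)^{1/2\alpha}r$ and $r_3=\min\{r_1,r_2\}$. Write $A_j=P^0_{jt/2}A_j'$. We first show that, for $\vartheta\in\{\beta-\nu,\theta\}$,
\begin{equation}\label{gain}
\tn{A_j'}_{\ell r,\vartheta}\lesssim\frac r{r_2}\Big(\frac r{r_3}\Big)^\vartheta\tn Q_{r,\vartheta}.
\end{equation}
For $j=n_0-1$ this claims no gain and is immediate. Otherwise let
\[
\Phi_{\xi,\zeta}(x,y)=p_{jt/2}(x-\xi)\big[p_{(n_0-1-j)t}(y-\xi-\zeta)-p_{(n_0-1-j)t}(y-\xi)\big].
\]
Since $Q1=0$, the density of $A_j'$ is obtained by integrating $\Phi_{\xi,\zeta}$ against $Q(\xi,\xi+d\zeta)\,d\xi$ on $\{\xi_1=0\}$, and then over common translations of $(x,y)$. By reflection symmetry we may replace $\Phi_{\xi,\zeta}$ by $\bar\Phi=\frac12(\Phi_{\xi,\zeta}+\Phi_{-\xi,-\zeta})$.

If $|\xi|+|\zeta|\le r_3$, the first-order terms in the Taylor expansion of $\bar\Phi$ cancel. Then \eqref{heat} gives
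\[
\iint w_{\ell r,\vartheta}\,|\bar\Phi|\,dx\,dy\lesssim\frac{|\zeta|}{r_2}\,\frac{|\xi|+|\zeta|}{r_3}.
\]
For all $\xi,\zeta$ the same integral is $\lesssim\min\{1,|\zeta|/r_2\}\,w_{\ell r,\vartheta}(\xi,\xi+\zeta)$, and we use this bound when $|\xi|+|\zeta|>r_3$. In both cases the result is $\lesssim(r/r_2)(r/r_3)^\vartheta\,w_{r,\vartheta}(\xi,\xi+\zeta)$. This proves \eqref{gain}.

The factors in \eqref{gain} sum over $j$ to $O(\ell^{2\alpha-1-\vartheta})$, which gives the second bound in \eqref{lin}.

For the first bound we use the remaining kernel $P^0_{jt/2}$. The integral of $\jp{\cdot/r_1}^{1+\theta}\bar p_{jt}$ over any translate of $V_\ps$ is $\lesssim r_1^{-d(m-|\ps|)}$. Hence
\[
[w_{\ell r,\beta-\nu}\hat A_j]_\ps\lesssim r_1^{-d(m-|\ps|)}\tn{A_j'}_{\ell r,\beta-\nu}.
\]
Also $\tn Q_{r,\beta-\nu}\lesssim r^{\gamma_+(m-1)}\|\hat Q\|_{(r)}$. We sum over $j\ge1$ and divide by $(\ell r)^{\gamma_+(|\ps|-1)}\|\hat Q\|_{(r)}$. If $|\ps|=m$, the result is
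\[
\lesssim\ell^{\gamma+\nu-\gamma_+(m-1)}\le\ell^{-\nu}.
\]
If $|\ps|<m$, we use $r^{\gamma_+}\le r^d$ and obtain
\[
\lesssim\sum_{j=1}^{n_0-1}\Big(\frac r{r_1}\Big)^d\frac r{r_2}\lesssim\ell^{2\alpha-1-d}+\ell^{-1}\log\ell\lesssim\ell^{-\nu}.
\]
This completes the proof of \eqref{lin}.

\step{Step 6: Iteration.}
Let $Y(t)$ be the maximum of $\|\hat Q_t^B\|_{(t^{1/2\alpha})}$ over $2\le|B|\le M$ and all assignments of species. By \eqref{semi}, $Q^B_{n_0t}$ equals $\mathcal AQ_t^B$ plus finitely many products, each of which contains at least two cumulants of two or more particles. As long as $Y(t)\le1$, Steps 3 and 5 give
\[
Y(n_0t)\le C\ell^{-\nu}Y(t)+C_\ell Y(t)^2 .
\]
Fix $\ell$ so large that $C\ell^{-\nu}\le\frac12\ell^{-\nu/2}$ and $C\ell^{2\alpha-1-\theta}\le\frac12\ell^{\gamma_+}$, and take $t_*=n_0$. By \eqref{start}, we can then fix $g$ so that $Y\le1$ and $C_\ell Y\le\frac12\ell^{-\nu/2}$ on $[1,n_0]$. Induction yields
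\begin{equation}\label{main}
\|\hat Q_t^B\|_{(r)}\lesssim r^{-\nu/2}\qquad\text{for }t\ge1,\quad r=t^{1/2\alpha},\quad2\le|B|\le M .
\end{equation}

\step{Step 7: The refined bound for pairs.}
Let $m=2$. Consider a composition of $j$ kernels, with successive configurations $x^0,\dots,x^j$, in which at least two factors are pair cumulants and the others are convolution kernels. We claim that
\begin{equation}\label{ww}
w_{r,\theta}(x^0,x^j)\le C^j\prod_{l=1}^jw_{r,\beta-\nu}(x^{l-1},x^l),
\end{equation}
where each weight on the right is taken for the type of its factor. Let $H=\max_l|x^l-x^{l-1}|$. If $\diam x^0\le4jH$, the claim follows from the factor $\jp{H/r}^{1+\theta}$ on the right. Otherwise all diameters are at least $\frac12\diam x^0$. The product is then $\gtrsim\jp{H/r}\jp{\diam x^0/r}^{2(\beta-\nu)}$, which suffices because $\theta\le2(\beta-\nu)$.

By \eqref{ww} and \eqref{comp}, such a composition has $\tn\cdot_{r,\theta}$-norm at most $C^jr^{\gamma_+}$ times the product of the $\|\cdot\|_{(r)}$-norms of the majorants.

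In \eqref{jumps}, the terms with exactly one pair cumulant sum to $\Theta_t$ if that cumulant is replaced by $\tilde\Theta$. The replacement error is controlled by \eqref{pair}, since $2q>d+\theta$. The other terms are controlled by the preceding paragraph. Therefore $Y'(t)=\tn{Q_t-\Theta_t}_{t^{1/2\alpha},\theta}$ is bounded on $[1,n_0]$.

We have the exact identity $\Theta_{n_0t}=\mathcal A\Theta_t$. Thus \eqref{semi}, \eqref{lin} and \eqref{main} give
\[
Y'(n_0t)\le\tfrac12\ell^{\gamma_+}Y'(t)+C_\ell r^{\gamma_+}.
\]
Hence $Y'(t)\lesssim r^{\gamma_+}$. Together with \eqref{main}, this is part ii).

\step{Step 8: Conclusion.}
The norm $\|\cdot\|_I$ corresponds to the partition $\ps$ that consists of $I$ and singletons. For $m=1$, part i) follows from \eqref{heat}, and for $t\le2$ it follows from \eqref{bounded}. Otherwise write $s=s_0+(t-1)$ with $1<s_0\le2$, so that
\[
Q_s^B=\sum_{\pi\vee\pi'=\{B\}}Q_{s_0}^\pi Q_{t-1}^{\pi'}.
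\]
We use \eqref{bounded} for the first factor and its gradient, and \eqref{main} for the second. This bounds the first two terms of $F_t^B$, with a majorant independent of $s_0$.

For the third term, note that each summand annihilates constants. The summand $Q^B_{s_0}P^0_{t-1}$ contributes $\chi^B_{s_0}$ to $\chi^B_s$, which is controlled by \eqref{bounded}. All other summands have majorants of norm $O(r^{-\nu/2})$, and $|y-x|\le r\,w_{r,\beta-\nu}$. This proves i).

Finally, $Q_t^B-P_h^0Q^B_{t-h}$ is the sum of the terms $Q_h^\pi Q^{\pi'}_{t-h}$ in \eqref{semi} with $|\pi|<m$. Apply \eqref{comp} with $\ps$ the partition into singletons. By \eqref{main}, each term contributes
\[
\lesssim h^{\gamma_+(m-|\pi|)/2\alpha}\,r^{\gamma_+(|\pi|-1)}\lesssim(h/t)^{\gamma/2\alpha}r^{\gamma_+(m-1)}.
\]
This is iii).\qed

\section*{Appendix}

\textbf{The free semigroup.} We use the standard bounds (see \cite[Section 2]{CZ} for $\alpha<1$)
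\begin{equation}\label{heat}
|\nabla^jp_t|\lesssim t^{-j/2\alpha}\bar p_t\quad(j=0,1,2),\qquad\bar p_t*\bar p_s\lesssim\bar p_{t+s},\qquad\bar p_t(\cdot+z)\lesssim\bar p_t\quad(|z|\lesssim t^{1/2\alpha}).
\end{equation}
They imply $\|P_t^0\diver f\|_{C^\theta}\lesssim t^{-\mu}\|f\|_\infty$ for $t\le T$.

\medskip\noindent\textbf{The macroscopic system.} The kernel $K$ is odd and integrable at infinity, so
\begin{equation}\label{Kb}
\|K*f\|_\infty+\|K_N*f\|_\infty\lesssim\|f\|_{C^\theta},\qquad\|(K-K_N)*f\|_\infty\lesssim\Lambda^{\beta-\theta}\|f\|_{C^\theta}.
\end{equation}
Hence $\|\mathcal B(f)\|_{L^1\cap L^\infty}\lesssim\|f\|_{L^1\cap L^\infty}\|f\|_{C^\theta}$, and a contraction argument gives a unique local regular solution. Since $\|\mathcal B(f)\|_\infty\lesssim\|f\|_\infty\|f\|_{C^\theta}$, the singular Gr\"onwall inequality \cite[Lemma 7.1.1]{He} extends this solution as long as $\|u\|_\infty$ stays bounded.

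The difference $u^z=u(\cdot+z)-u$ satisfies
\[
\|u^z(t)\|_{C^\theta}\lesssim|z|\,t^{-1/2\alpha}+\int_0^t(t-s)^{-\mu}\|u^z(s)\|_{C^\theta}\,ds .
\]
The same Gr\"onwall inequality and \eqref{Kb} give
\begin{equation}\label{lip}
\|v(t)\|_\infty\lesssim1,\qquad\|\nabla v(t)\|_\infty\lesssim t^{-1/2\alpha}.
\end{equation}
So $\bar X_k$ is well defined. Its law and $u_i/\|u_i^0\|_1$, with $i=i(k)$, solve the same linear mild equation with bounded drift. They agree by Gr\"onwall's inequality in total variation.

\medskip\noindent\textbf{An interior estimate.} The noise acts on one particle at a time, so its L\'evy measure on configurations is singular. We therefore include a proof of the following bound.

\begin{lemma}\label{interior}
Let $U$ be bounded on $[0,1]\times(\R^d)^m$. Suppose that on $[0,1]\times\overline{\ball_1(0)}$ the functions $U$ and $\nabla U$ are continuous and $|\partial_tU-\mathcal LU|\le C_1|\nabla U|+F$ in distributions. Then
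\[
\|\nabla U(1)\|_{C^\theta(\ball_{1/8}(0))}\le C(C_1)\big(\|U\|_\infty+F\big).
\]
\end{lemma}

\begin{proof}
For $\alpha=1$ this is a classical interior estimate for the heat equation. Let $\alpha<1$. Take a smooth cut-off $\varphi$ that is supported in $(\frac12,1]\times\ball_{1/2}(0)$ and equals $1$ near $\{1\}\times\ball_{1/8}(0)$. Splitting the jumps at size $\eps<1/4$ gives
\[
|\mathcal L(\varphi U)-\varphi\mathcal LU|\le C\eps^{2-2\alpha}H+C_\eps\|U\|_\infty,\qquad H=\sup_{[1/2,1]\times\ball_{3/4}(0)}|\nabla U| .
\]
Duhamel's formula for $\varphi U$ and $1+\theta<2\alpha$ yield
\[
\|\nabla U(1)\|_{C^\theta(\ball_{1/8}(0))}\le C(C_1+\eps^{2-2\alpha})H+C_\eps(\|U\|_\infty+F).
\]
It remains to bound $H$. Let $\mathsf d(t,x)=\min\{t^{1/2\alpha},1-|x|\}$ and $H'=\sup\mathsf d\,|\nabla U|<\infty$. Rescale the last estimate to the cylinder of radius $\eps\,\mathsf d(t,x)$ that ends at $(t,x)$. This replaces $C_1$ by at most $C_1\eps^{2\alpha-1}$, and gives
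\[
H'\le C(C_1\eps^{2\alpha-1}+\eps^{2-2\alpha})H'+C_\eps(\|U\|_\infty+F).
\]
For small $\eps$ the first term can be absorbed. Since $H\lesssim H'$, the lemma follows.
\end{proof}

\end{document}
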